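\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[ruled,vlined]{algorithm2e}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{exam}[theo]{Example}
\newtheorem{question}[theo]{Question}

\def\bbR{\mathbb{R}}
\def\bbC{\mathbb{C}}
\def\bbZ{\mathbb{Z}}
\def\bbF{\mathbb{F}}
\def\bbD{\mathbb{D}}
\def\bbH{\mathbb{H}}
\def\mcF{\mathcal{F}}
\def\Po{\mathcal{P}}
\def\Oh{\mathcal{O}}
\def\ii{\mathrm{i}}
\def\size{\mathsf{size}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Computing the Connected Components and the Dimension\\
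of Semialgebraic Sets in Time $(qD)^{\Oh(n)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that counts the connected components of a semialgebraic set defined by an arbitrary Boolean formula, decides whether two points lie in the same component, and computes the dimension. For $q$ polynomials of degree at most $D$ in $n$ variables, its cost is $(qD)^{\Oh(n)}$ times the size of the formula, on every input. This is polynomial in the classical bound on the number of components. With the same exponent we compute the mod~2 Betti numbers of basic sets and evaluate connecting paths in closed sets.

The best previous exponent for connectivity was quadratic in $n$, and it was superlinear even for smooth algebraic sets.
\end{abstract}

\section{Introduction}

In~\cite{BCTC2}, which builds on~\cite{BCL,BCTC1}, B\"urgisser, Cucker and Tonelli-Cueto compute the homology of a set in $\bbR^n$ defined by $q$ polynomials of degree at most $D$. Up to the size of the defining formula, their cost is $q^{\Oh(n)}(nD\kappa)^{\Oh(n^2)}$, where $\kappa$ is a condition number that may be infinite. The Betti numbers themselves are at most $(qD)^{\Oh(n)}$, by the bounds of Ole\u{\i}nik, Petrovski\u{\i}, Thom and Milnor and their extensions~\cite{BPR,GV}. One would like algorithms whose cost is polynomial in this bound on all inputs. Such algorithms are known for testing emptiness and for the Euler characteristic~\cite{BPR}. None has been known for the zeroth homology group, that is, for the connected components.

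This case, the connectivity problem, is the algebraic core of robot motion planning. Schwartz and Sharir~\cite{SchSh} solved it in doubly exponential time. Canny~\cite{Canny} introduced \emph{roadmaps}, which are curves with a nonempty connected trace on every component. They led to the deterministic bound $q^{n+1}D^{\Oh(n^2)}$ of Basu, Pollack and Roy~\cite{BPR00}, and for semialgebraic sets the exponent $n^2$ has not been lowered since (see~\cite[\S1]{PSS}). For algebraic sets it was lowered to $\Oh(n^{3/2})$ in~\cite{SS11,BRSS}, and Basu and Roy~\cite{BR14} reached the cost $(n^{\log n}D)^{\Oh(n\log^2n)}$. Under regularity assumptions there are Monte Carlo algorithms of cost $(nD)^{\Oh(n\log n)}$~\cite{SS17,PSS}. The distance between these bounds and $D^{\Oh(n)}$ is the motivating problem of that literature; see the introduction of~\cite{BR14}.

In this paper we obtain a linear exponent for all semialgebraic sets. The same method gives a linear exponent for the dimension.

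Fix $n\ge2$, $q\ge1$ and $D\ge2$. Let $p=(p_1,\dots,p_q)$ be polynomials in $\bbR[X_1,\dots,X_n]$ of degree at most $D$. Let $\Phi$ be a Boolean formula with atoms $p_i\propto0$, where $\propto\,\in\{<,\le,=,\ge,>\}$. As in~\cite{BCTC2}, we write $\size(\Phi)$ for its size and $W(p,\Phi)\subseteq\bbR^n$ for the set it defines. \emph{Throughout the paper, homology has coefficients in $\bbF_2$.}

\begin{theo}\label{thm:main}
There is a deterministic algorithm that, given $(p,\Phi)$, performs the following tasks for $W=W(p,\Phi)$.
\begin{description}
\item[(i)] It counts the connected components of $W$ and returns exactly one point in each.
\item[(ii)] Given $x,y\in W$, it decides whether they lie in the same component.
\item[(iii)] It computes the dimension of every component, and hence $\dim W$.
\item[(iv)] If $\Phi$ is a conjunction of atoms, it computes $\dim H_j(W;\bbF_2)$ for all $j$.
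\end{description}
It uses at most $\size(\Phi)\,(qD)^{\Oh(n)}$ arithmetic operations and comparisons. If the input numbers are rational, of bit size at most $\tau$, it uses $\size(\Phi)\,\tau^{\Oh(1)}(qD)^{\Oh(n)}$ bit operations.
\end{theo}

In motion planning one also wants the motion. For closed sets we can evaluate one at any time and to any precision.

\begin{theo}\label{thm:path}
Let $p,x,y$ be rational of bit size at most $\tau$. Assume that $W=W(p,\Phi)$ is closed and that $x,y$ lie in the same component of $W$. Then there is a continuous path $\gamma:[0,1]\to W$ from $x$ to $y$ with the following property. From $(p,\Phi,x,y)$, an integer $k\ge1$ and a rational $t\in[0,1]$ of bit size at most $k$, a deterministic algorithm computes a point of $W$ within $2^{-k}$ of $\gamma(t)$, using $\size(\Phi)\,(\tau+k)^{\Oh(1)}(qD)^{\Oh(n)}$ bit operations.
\end{theo}

We add some remarks on these statements.
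\begin{description}
\item[(a)] The order of the exponent is optimal. One polynomial of even degree $D$ can have $(D/2)^n$ isolated real zeros, so the output in~(i) can be that long. The points $(0,0)$ and $(0,1)$ of $\bbR^n\times\bbR$ are connected in $\{w(w-1)P(x)=0\}$ if and only if $P$ has a real zero. Since a 3-CNF formula in $n$ variables is encoded by one polynomial $P$ of degree six, the Exponential Time Hypothesis excludes time $2^{o(n)}$ for (ii) and~(iii), even with $q=1$ and $D=8$. We do not optimize the constant in the exponent; when $q$ is much larger than $D^n$, the bound of~\cite{BPR00} is better by this constant.

\item[(b)] The established bounds for the dimension have exponent $\Oh(k(n-k))$ for a set of dimension $k$, which is quadratic in the worst case~\cite{Vor,Koi,BPR}. A probabilistic algorithm with linear exponent was announced in the preprint~\cite{ST}, but the later paper~\cite{LS} still gives $\Oh(k(n-k))$ as the state of the art.

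\item[(c)] The computation behind~(iv) is the tool from which the other parts are derived, and its linear exponent is what we need. We do not compute integral homology in positive degrees, and we do not construct a roadmap.

\item[(d)] The topological ingredients are classical. They are Picard--Lefschetz theory~\cite{AGV,Lam}, Gabrielov's intersection matrix of a direct sum~\cite{Gab}, and Smith theory as used for real varieties by Rokhlin and Kharlamov (see~\cite{DK}). The link between real critical points and vanishing cycles goes back to A'Campo~\cite{AC75,AC03} and Gusein-Zade~\cite{GZ}. Closest to our method is the work of Vassiliev~\cite[Ch.~V]{Vas}, who enumerates real morsifications of a singularity by updating intersection matrices. Picard--Lefschetz theory is used to compute with complex hypersurfaces in~\cite{LPV}. Our contribution is to show that one intersection matrix of exponential size can be computed exactly with a linear exponent, and that the problems above reduce to ranks of such matrices. This avoids the recursion on fibers that causes the superlinear exponents of roadmap algorithms.
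\end{description}

\noindent{\bf Structure of the paper.}\quad
Section~\ref{sec:overview} states the intermediate results, describes the algorithm, and deduces Theorem~\ref{thm:main}. Section~\ref{sec:rank} expresses the homology of a real sublevel set through an intersection matrix, and Section~\ref{sec:track} computes this matrix. Section~\ref{sec:reduction} passes from sublevel sets to semialgebraic sets and proves Theorem~\ref{thm:path}. Section~\ref{sec:concl} lists some questions.

{\small\tableofcontents}

\section{Overview of the Algorithm}\label{sec:overview}

We write $\Po(X):=\sum_j\dim H_j(X)\,T^j$ for the Poincar\'e polynomial of a semialgebraic set~$X$.

\subsection{Cost, sample points and auxiliary numbers}

We use a notion of cost that also controls bit complexity. An algorithm with real input $y$ has \emph{cost at most $M$} if two conditions hold. It performs at most $M$ ring operations, sign tests and bit operations. Moreover, every real number it computes, viewed as a formal polynomial in $y$ with rational coefficients, has degree at most $M$ and, over a common denominator, bit size at most $M$. On rational input of bit size $\tau$, such an algorithm takes $(M\tau)^{\Oh(1)}$ bit operations. Determinants and characteristic polynomials have polynomial cost~\cite{Ber}. So does finding the sign of a univariate polynomial at the real roots of another one~\cite[Ch.~10]{BPR}.

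Our only other subroutine is the following standard one; see~\cite{Ren} and \cite[Theorem~13.22]{BPR}. It can be run without divisions, and it obeys the above bounds on degrees and bit sizes.

\begin{prop}[Sampling]\label{prop:sample}
Given $s$ real polynomials $f=(f_1,\dots,f_s)$ of degree at most $e\ge2$ in $k$ variables, one can compute with cost $(se)^{\Oh(k)}$ a list of points, with their sign vectors, that meets every connected component of every nonempty set $\{\sgn f=\sigma\}$. Each point has the form $(h_1(\theta),\dots,h_k(\theta))/h_0(\theta)$, where $\theta$ is a specified real root of $h$, and $h,h_0,\dots,h_k$ are computed univariate polynomials.\qed
\end{prop}

The next lemma is the usual way of computing with infinitesimals and algebraic numbers.

\begin{lem}\label{lem:aux}
Consider an algorithm of cost $M$ with real input $(y,\theta)$ and discrete output. From $y$ alone one can compute, with cost $M^{\Oh(1)}$,
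\begin{enumerate}
\item its output for all sufficiently large $\theta$, or for all sufficiently small $\theta>0$;
\item its output when $\theta$ is a specified real root of a nonzero polynomial of degree at most $M$ whose coefficients are among the entries of $y$.
\end{enumerate}
\end{lem}

\begin{proof}
Run the algorithm with $\theta$ as an indeterminate. Every computed quantity is a polynomial in $\theta$ of degree at most $M$. In case~1 its sign is that of its highest, respectively lowest, nonzero coefficient. In case~2 its sign is found by univariate sign determination.
\end{proof}

We call such a $\theta$ an \emph{auxiliary number}. The lemma can be nested. For instance, $0<\varepsilon\ll\delta\ll1$ means that $\delta$ is sufficiently small and that $\varepsilon$ is sufficiently small given $\delta$. A sample point is passed to a subroutine by means of the two auxiliary numbers $\theta$ and $1/h_0(\theta)$. Everywhere below, \emph{the depth of nesting is bounded by an absolute constant}. Auxiliary numbers therefore change only the constants in our exponents.

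\subsection{Morse polynomials and their intersection matrices}\label{sec:matrices}

Let $d\ge4$ be even and put $\mu:=(d-1)^n$. Let $\mcF$ be the affine space of complex polynomials
\[
F=X_1^d+\dots+X_n^d+(\text{terms of degree}<d).
\]
The partial derivatives of $F$ have the pairwise coprime leading monomials $X_k^{d-1}$, so they form a Gr\"obner basis. The quotient of $\bbC[X]$ by them has as a basis the $\mu$ monomials with all exponents at most $d-2$. Let $\chi_F$ be the characteristic polynomial of multiplication by $F$ on this quotient. By Stickelberger's theorem, its roots are the values of $F$ at its critical points, counted with multiplicity.

We call $F$ \emph{strictly Morse} if $\chi_F$ has no multiple root. Then $F$ has $\mu$ nondegenerate critical points with distinct values. If $F$ is also real, a critical value is real exactly when its critical point is.

Fix $a\in\bbR$ and define the \emph{abscissa} of $z\in\bbC$ as
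\[
u(z):=\re z-a\im z .
\]
We call $a$ \emph{admissible} for a strictly Morse $F$ if the critical values $c_1,\dots,c_\mu$ have distinct abscissas. In that case, take a horizontal line above all the $c_j$, and join it to each $c_j$ by the segment of constant abscissa. This segment defines a vanishing cycle $\Delta_j$ in the $(n-1)$st homology of a fiber of $F$; the definitions are recalled in~\S\ref{sec:PL}. We identify the homology groups of the fibers over the line by parallel transport.

\begin{defi}
The \emph{intersection matrix} $A(F,a)\in\bbF_2^{\mu\times\mu}$ has as entries the intersection numbers $\langle\Delta_i,\Delta_j\rangle$. It is symmetric, with zero diagonal.
\end{defi}

There is one polynomial for which we can write this matrix down. Put $r_j:=2^jd!$ for $1\le j\le d-1$, and
\[
g(X):=d\int_0^X\prod_{j=1}^{d-1}(s-r_j)\,\mathrm{d}s,\qquad v_j:=g(r_j),\qquad L:=1+2\max_j|v_j| .
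\]
The polynomial $g$ is monic with integer coefficients. The \emph{start polynomial} is
\begin{equation}\label{eq:G}
G:=\sum_{k=1}^nL^{kd}\,g(X_k/L^k)\in\mcF .
\end{equation}
Its coefficients are integers of bit size $(nd)^{\Oh(1)}$. Its critical points are $(L^kr_{\alpha_k})_{k\le n}$, for $\alpha\in\{1,\dots,d-1\}^n$. Let $E$ be the square matrix of size $d-1$ with $E_{ij}=1$ if $i=j$, or if $i$ is odd and $|i-j|=1$, and with $E_{ij}=0$ otherwise.

\begin{prop}\label{prop:start}
The polynomial $G$ is strictly Morse, every $a$ is admissible for it, and $A(G,a)=E^{\otimes n}+(E^{\otimes n})^{\mathsf T}$.
\end{prop}

The proof is in~\S\ref{sec:start}.

\subsection{Homology of real sublevel sets}

Let $F\in\mcF$ be real and strictly Morse. On $\bbR^n$ it is proper and bounded below. Let $\xi_1,\dots,\xi_m$ be its real critical points, numbered so that their values satisfy $c_1<\dots<c_m$, and let $\ind\xi_k$ be the Morse index.

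Choose $a$ so large that $\im c>\im c'$ implies $u(c)<u(c')$ for all critical values $c,c'$. Then $a$ is admissible, and no nonreal critical value has its abscissa in $[c_1,c_m]$. Define a strictly upper triangular matrix $N\in\bbF_2^{m\times m}$ by
\[
N_{ij}:=A(F,a)_{ij}\qquad(1\le i<j\le m).
\]
Let $N_k$ be its leading $k\times k$ block, with $\rank N_0:=0$. The \emph{weight} of $\xi_k$ is
\begin{equation}\label{eq:weight}
\omega_k:=\begin{cases}
T^{\ind\xi_k}&\text{if }\rank N_k=\rank N_{k-1},\\
-T^{\ind\xi_k-1}&\text{otherwise.}
\end{cases}
\end{equation}

\begin{theo}[Rank Theorem]\label{thm:rank}
Let $c_k\le b<c_{k+1}$, where $c_{m+1}:=\infty$, and let $K=\{x\in\bbR^n\mid F(x)\le b\}$. Then
\[
\sum_j\dim H_j(K)=k-2\rank N_k .
\]
Moreover, every connected component $C$ of $K$ satisfies $\Po(C)=\sum_{\xi_i\in C}\omega_i$.
\end{theo}

\begin{exam}
For $n=2$ and $d=4$, the polynomial $G$ has four minima, four saddles and one maximum, which has the largest critical value. By Proposition~\ref{prop:start}, the nonzero part of $N_8$ is the vertex--edge incidence matrix of a square. It has rank~3. The sublevel set just below the maximum is an annulus, and its total Betti number is $8-2\cdot3$. The last column of $N_9$ has eight ones and raises the rank to~4. The sublevel set becomes a disk, with total Betti number $9-2\cdot4$.
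\end{exam}

\begin{theo}[Tracking Theorem]\label{thm:track}
Given a real strictly Morse $F\in\mcF$, one can compute the points $\xi_1,\dots,\xi_m$ and their weights with cost $d^{\Oh(n)}$.
\end{theo}

These two theorems are proved in Sections~\ref{sec:rank} and~\ref{sec:track}. For the second, we join $G$ to $F$ by a path of \emph{complex} strictly Morse polynomials. Along it the intersection matrix changes only at the \emph{crossing times}, when two critical values have the same abscissa. There are $d^{\Oh(n)}$ crossing times, and each change is a short sequence of row and column operations.

\begin{algorithm}[H]
\DontPrintSemicolon
\caption{\textsc{Weights}}
\KwIn{a real strictly Morse polynomial $F\in\mcF$}
choose a large $a$ and a path $F_t$ of strictly Morse polynomials from $G$ to $F$\;
$A\leftarrow E^{\otimes n}+(E^{\otimes n})^{\mathsf T}$\;
\For{each crossing time $t^*$, in increasing order}{
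bubble sort the order of the abscissas before $t^*$ into their order after $t^*$\;
\For{each swap, of $i$ and $j$ say, where $\im c_i(t^*)<\im c_j(t^*)$}{
if $A_{ij}=1$, add row $j$ to row $i$ and then column $j$ to column $i$\;}}
extract $N$ from $A$; compute the points $\xi_k$ and their indices\;
\KwOut{the points $\xi_k$ and the weights~\eqref{eq:weight}}
\end{algorithm}

\subsection{Algebraic sets and sign conditions}

The zero set of a polynomial $P\ge0$ has the homology of $\{G+\lambda P\le\rho\}$ when $1\ll\rho\ll\lambda$. This leads to the following result, which assumes neither smoothness nor boundedness.

\begin{prop}\label{prop:alg}
Let $V\subseteq\bbR^n$ be the zero set of a given polynomial of degree at most $e\ge2$. With cost $e^{\Oh(n)}$ one can
\begin{description}
\item[(1)] compute $\Po(V)$;
\item[(2)] decide whether two given points of $V$ lie in the same component;
\item[(3)] compute $\Po(C)$ for the component $C$ containing a given point of $V$.
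\end{description}
\end{prop}

For $\sigma\in\{-1,0,1\}^q$ put $S_\sigma:=\{x\in\bbR^n\mid\sgn p(x)=\sigma\}$. A \emph{piece} of $p$ is a connected component of some $S_\sigma$. A piece $C$ \emph{touches} a piece $C'$ if $C\cap\overline{C'}\ne\varnothing$.

\begin{prop}\label{prop:pieces}
Given $p$, with cost $(qD)^{\Oh(n)}$ one can
\begin{description}
\item[(1)] list exactly one point in each piece, and find the piece containing a given point;
\item[(2)] compute the Poincar\'e polynomial and the dimension of each piece;
\item[(3)] determine which pieces touch which.
\end{description}
\end{prop}

\begin{prop}\label{prop:basic}
Let $W=\{x\mid g_j(x)>0,\ h_i(x)\ge0\text{ for all }i,j\}$, for finitely many polynomials $g_j,h_i$. Let $f_1,\dots,f_r$ be the polynomials $g_j-\delta$, $h_i$ and $1-\delta\|X\|^2$. For $0<\varepsilon\ll\delta\ll1$, the set $\{f_1+\varepsilon>0,\dots,f_r+\varepsilon>0\}$ has the same homology as $W$.
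\end{prop}

The three propositions are proved in Section~\ref{sec:reduction}.

\subsection{The algorithm}

\begin{algorithm}[H]
\DontPrintSemicolon
\caption{\textsc{Components}}
\KwIn{a tuple $p$ and a Boolean formula $\Phi$ over $p$}
compute one point in each piece of $p$, and the dimension of each piece\;
keep the pieces whose sign vector satisfies $\Phi$\;
form the graph on these pieces in which two are adjacent if one touches the other\;
\KwOut{for each connected component of the graph, the point of one of its pieces and the largest dimension of its pieces}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $W$ is the disjoint union of the pieces that are kept. If $C$ touches $C'$, then $C\cup C'$ is connected. So the union of the pieces in a component of the graph is connected. It is also closed in $W$, because a point of $W$ in the closure of $C'$ lies in a kept piece that touches $C'$. These finitely many unions are therefore the connected components of $W$. This gives (i) and~(iii). For~(ii), find the pieces containing $x$ and $y$ and consult the graph.

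For~(iv), write each equation as two lax inequalities and apply Proposition~\ref{prop:basic}, with $\delta$ and $\varepsilon$ as auxiliary numbers. The resulting set is a union of pieces of a tuple of $\Oh(q)$ polynomials, all with the same sign vector. Its Poincar\'e polynomial is the sum of theirs.

The formula $\Phi$ is evaluated at $(qD)^{\Oh(n)}$ sign vectors. Everything else has cost $(qD)^{\Oh(n)}$, by Proposition~\ref{prop:pieces} and Lemma~\ref{lem:aux}. Both complexity bounds follow from our definition of cost.
\end{proof}

\section{The Rank Theorem}\label{sec:rank}

We realize the real sublevel set as the fixed set of complex conjugation on a pair of spaces whose homology lies in a single degree. Smith theory then reduces the problem to finding the matrix of conjugation, and this matrix turns out to be $I+N_k$.

\subsection{Vanishing cycles}\label{sec:PL}

Let $F$ range over a compact subset of $\mcF$. There is $\kappa>0$ such that $\|\nabla F(x)\|\ge\kappa\|x\|^{d-1}$ for all large $x\in\bbC^n$, so the critical points and values are bounded. Let $\bbD\subset\bbC$ be a closed disk about $0$ whose interior contains the critical values and all the paths and rectangles used below.

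\begin{lem}\label{lem:transversal}
For all sufficiently large $r$, uniformly in $F$ and $z\in\bbD$, the fiber $F^{-1}(z)$ is transversal to the sphere $\|x\|=r$.
\end{lem}

\begin{proof}
If transversality fails at $x$, then $\nabla F(x)$ is a complex multiple of $\bar x$. Hence $|\sum_kx_k\partial_kF(x)|=\|x\|\,\|\nabla F(x)\|\ge\kappa r^d$. By Euler's identity, $\sum_kX_k\partial_kF-d\cdot F$ has degree less than $d$. Since $F(x)\in\bbD$, the same sum is $\Oh(r^{d-1})$. This is impossible for large $r$.
\end{proof}

Let $B\subset\bbC^n$ be the closed ball of such a radius $r$. We take it large enough to contain the critical points, and all real $x$ with $F(x)\in\bbD$. For $Q\subseteq\bbD$ put $Y_Q:=B\cap F^{-1}(Q)$. By Ehresmann's theorem, the manifolds with boundary $Y_z$ form a fiber bundle over the pairs $(F,z)$ with $z$ not critical for $F$. The groups $H_{n-1}(Y_z)$ thus form a local system, and parallel transport preserves their intersection forms $\langle\,,\rangle$. Enlarging $r$ does not change this local system.

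As $r\to\infty$, the rescaled polynomial $r^{-d}F(rX)$ tends to $X_1^d+\dots+X_n^d$. A strictly Morse $F$ on $B$ is therefore a morsification of this isolated singularity, and the classical theory applies. We use the following facts from \cite[Chs.~1--2]{AGV}; see also \cite[\S\S5--6]{Lam}. Modulo~2, no orientations or signs are involved.

A \emph{vanishing path} goes from a noncritical $z$ to a critical value $c$ and otherwise avoids the critical values.
\begin{description}
\item[(PL1)] A vanishing path $\gamma$ defines a \emph{vanishing cycle} $\Delta_\gamma\in H_{n-1}(Y_z)$. In Morse coordinates, where $F=c+\sum y_k^2$, take the sphere cut out by $\sqrt{z'-c}\,\bbR^n$ in the fiber over a point $z'$ of $\gamma$ near $c$, and transport it along $\gamma$. The class $\Delta_\gamma$ is preserved, up to parallel transport, when $(F,\gamma)$ is deformed through strictly Morse polynomials and vanishing paths. It satisfies $\langle\Delta_\gamma,\Delta_\gamma\rangle=0$.
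\item[(PL2)] The loop that follows $\gamma$, circles $c$ once in either direction and returns, acts on $H_{n-1}(Y_z)$ by $v\mapsto v+\langle v,\Delta_\gamma\rangle\Delta_\gamma$.
\item[(PL3)] Let $Q\subset\bbD$ be a closed rectangle with no critical value on its boundary, and let $z\in\partial Q$. Join $z$ to the critical values in $Q$ by simple vanishing paths in $Q$ that meet only at $z$. Then their vanishing cycles are linearly independent, $H_j(Y_Q,Y_z)=0$ for $j\ne n$, and the boundary map sends $H_n(Y_Q,Y_z)$ isomorphically onto the span of these cycles.
\end{description}
In (PL3), the Lefschetz thimbles are a basis of the relative homology. Their boundaries are independent because they are part of a distinguished basis of $H_{n-1}(Y_z)$ \cite[Theorem~2.1]{AGV}.

By (PL1) and (PL2), winding of $\gamma$ around its own endpoint does not affect $\Delta_\gamma$. Next, suppose that two vanishing paths $\gamma,\gamma'$ differ only in that they pass on opposite sides of some other critical value. Let $\eta$ follow them up to that place and then end at this critical value. Then (PL2) gives
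\begin{equation}\label{eq:jump}
\Delta_{\gamma'}=\Delta_\gamma+\langle\Delta_\gamma,\Delta_\eta\rangle\,\Delta_\eta .
\end{equation}

\subsection{A lemma from Smith theory}

Let $\iota$ denote complex conjugation. The next lemma is a special case of the localization theorem for involutions \cite[Ch.~VII]{Bredon}. We include a direct proof.

\begin{lem}\label{lem:smith}
Let $Y'\subseteq Y\subset\bbC^n$ be compact, semialgebraic and $\iota$-invariant. Assume that $Y'\cap\bbR^n=\varnothing$ and that $H_j(Y,Y')=0$ for $j\ne n$. Then
\[
\sum_j\dim H_j(Y\cap\bbR^n)=\dim H_n(Y,Y')-2\rank(1+\iota_*),
\]
where $\iota_*$ is the induced map on $H_n(Y,Y')$.
\end{lem}

\begin{proof}
Triangulate the semialgebraic quotient $Y/\iota$ compatibly with the images of $Y'$ and $Y\cap\bbR^n$, subdivide barycentrically, and lift to $Y$. Then $\iota$ permutes the simplices and moves every simplex that is not contained in $\bbR^n$. Let $C=\bigoplus_jC_j$ be the chain complex of $(Y,Y')$, and put $\nu:=1+\iota$. The maps $\partial$ and $\nu$ commute and have square zero, so $\mathfrak d:=\partial+\nu$ has square zero. We compute the homology of $(C,\mathfrak d)$ in two ways.

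Let $C^\bbR\subseteq C$ be spanned by the real simplices. On it, $\mathfrak d=\partial$. On $C/C^\bbR$ the kernel of $\nu$ equals its image. If $v\neq0$ is a $\mathfrak d$-cycle of this quotient, its component of highest degree is killed by $\nu$, so it equals $\nu w$ for some $w$ of the same degree. Then $v+\mathfrak dw$ has only components of lower degree. By induction, $C/C^\bbR$ is $\mathfrak d$-acyclic. Hence $H(C,\mathfrak d)\simeq\bigoplus_jH_j(Y\cap\bbR^n)$.

Now put
\[
C':=\partial C_{n+1}\oplus\bigoplus_{j>n}C_j,\qquad C'':=(C_n\cap\ker\partial)\oplus\bigoplus_{j>n}C_j .
\]
Both are stable under $\partial$ and $\nu$. By hypothesis, $C'$ and $C/C''$ are $\partial$-acyclic. In either of them, the component of lowest degree of a $\mathfrak d$-cycle $v\neq0$ is killed by $\partial$, so it equals some $\partial w$. Then $v+\mathfrak dw$ has only components of higher degree. Thus $C'$ and $C/C''$ are $\mathfrak d$-acyclic. It follows that $H(C,\mathfrak d)$ is the homology of $1+\iota_*$ acting on $C''/C'=H_n(Y,Y')$, which has the stated dimension.
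\end{proof}

\subsection{Proof of Theorem~\ref{thm:rank}}

The real set $\{F\le c_k\}$ is a deformation retract of $\{F\le b\}$ for $c_k<b<c_{k+1}$ \cite[\S3]{Milnor}, so we may assume $b>c_k$. Choose a real $z_0<c_1$, and choose $h>0$ smaller than $|\im c|$ for every nonreal critical value $c$. The critical values in the rectangle $Q:=[z_0,b]+\ii[-h,h]$ are exactly $c_1,\dots,c_k$. The pair $(Y_Q,Y_{z_0})$ is $\iota$-invariant. As $c_1$ is the minimum of $F$ on $\bbR^n$,
\[
Y_Q\cap\bbR^n=K\qquad\text{and}\qquad Y_{z_0}\cap\bbR^n=\varnothing .
\]

Join $z_0$ to $c_1,\dots,c_k$ by nested arcs in the upper half of $Q$, and let $\Delta_1^+,\dots,\Delta_k^+$ be their vanishing cycles. Let $\Delta_j^-$ be the vanishing cycles of the conjugate arcs. Since $F$ is real, $\iota_*\Delta_j^-=\Delta_j^+$.

The union of the strip $\{0<\im z\le h\}$ and the half-strip $\{\im z>0,\ c_1\le u(z)\le c_m\}$ is simply connected. By the choice of $h$ and $a$, it contains no critical value. Apart from their real endpoints, it contains the upper arcs, and also the segments used to define $N$ and the part of the horizontal line between them. Therefore
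\begin{equation}\label{eq:N}
\langle\Delta_i^+,\Delta_j^+\rangle=N_{ij}\qquad(i<j\le k).
\end{equation}

Fix $j\le k$. For $0\le i<j$, let $\Delta^{(i)}$ be the vanishing cycle of the path in $Q$ from $z_0$ to $c_j$ that moves from left to right, below $c_1,\dots,c_i$ and above $c_{i+1},\dots,c_{j-1}$. Thus $\Delta^{(0)}=\Delta_j^+$ and $\Delta^{(j-1)}=\Delta_j^-$. By~\eqref{eq:jump},
\[
\Delta^{(i)}=\Delta^{(i-1)}+\langle\Delta^{(i-1)},\Delta_i^-\rangle\,\Delta_i^-\qquad(1\le i<j).
\]
The paths defining $\Delta^{(i-1)}$ and $\Delta_i^-$ can be taken to coincide up to a real point just left of $c_i$. Replace this common part by its conjugate. This does not change the intersection number, and it turns the two cycles into $\Delta_j^+$ and $\Delta_i^+$. By~\eqref{eq:N}, $\langle\Delta^{(i-1)},\Delta_i^-\rangle=N_{ij}$. Summing over $i$ gives
\[
(1+\iota_*)\Delta_j^-=\Delta_j^-+\Delta_j^+=\sum_{i<j}N_{ij}\Delta_i^- .
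\]
The boundary map in (PL3) commutes with $\iota_*$. So $H_n(Y_Q,Y_{z_0})$ has dimension $k$, and $1+\iota_*$ acts on it with matrix $N_k$. Lemma~\ref{lem:smith} gives the first claim.

We turn to the second claim. When the level passes $c_i$, the sublevel set changes, up to homotopy, by the attachment of one cell of dimension $\ind\xi_i$ at $\xi_i$ \cite[\S3]{Milnor}. Its Poincar\'e polynomial then changes either by $T^{\ind\xi_i}$ or by $-T^{\ind\xi_i-1}$, as in the incremental algorithm of~\cite{DE}. By the first claim, the total Betti number changes by $1-2(\rank N_i-\rank N_{i-1})$. So the change of the Poincar\'e polynomial is $\omega_i$.

Finally, let $C$ be a component of $K$. Every sublevel set below level $b$ is the disjoint union of two compact sets, its part in $C$ and its part outside $C$. The cell at $\xi_i$ is attached to the part that contains $\xi_i$, and the other part keeps its homotopy type. Hence $\Po(C)=\sum_{\xi_i\in C}\omega_i$.\qed

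\section{The Tracking Theorem}\label{sec:track}

\subsection{Proof of Proposition~\ref{prop:start}}\label{sec:start}

The formula is Gabrielov's~\cite{Gab}, reduced modulo~2. We prove it because we need it for our particular system of paths.

\emph{The critical values.} We have $g'(2x)\,(x-r_{d-1})=2^{d-1}(x-d!)\,g'(x)$. Hence $|g'(2x)|\ge|g'(x)|$ for $r_1\le x\le r_{d-2}$. Integrating over $[r_j,r_{j+1}]$ gives $|v_{j+2}-v_{j+1}|\ge2|v_{j+1}-v_j|$. These differences alternate in sign, so the integers $v_j$ are distinct. Since $|v_i-v_j|<L$, the $\mu$ critical values $c_\alpha=\sum_kL^{kd}v_{\alpha_k}$ of $G$ are distinct too. They are real, so every $a$ is admissible. For the same reason, $A(G,a)$ can be computed with any vanishing paths in the open upper half-plane $\bbH$.

\emph{One variable.} The set $g^{-1}(\bbH)$ consists of $d$ sheets, each mapped biholomorphically onto $\bbH$. The points $r_j$ cut $\bbR$ into open intervals $I_0,\dots,I_{d-1}$, and each $I_l$ is bordered on one side by a sheet $\Sigma_l$. The two sheets adjacent to $r_j$ are $\Sigma_{j-1}$ and $\Sigma_j$. The monodromy group of $g$ is thus generated by the transpositions of $\Sigma_{j-1}$ and $\Sigma_j$. This group is transitive, so $\Sigma_0,\dots,\Sigma_{d-1}$ are all the $d$ sheets. In particular they are distinct.

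For $0<\theta<\pi$, let $\Gamma_j^\theta$ be the union of the two lifts, starting at $r_j$, of the ray $v_j+e^{\ii\theta}[0,\infty)$. It is a smooth arc, with a parameter $s\in\bbR$ in which $g=v_j+e^{\ii\theta}s^2$. Fix $0<\theta<\theta'<\pi$. We claim that $\Gamma_i^\theta$ and $\Gamma_j^{\theta'}$ meet transversally, in exactly $E_{ij}$ points.
\begin{itemize}
\item If $i=j$, the arcs meet only at $r_j$, at the angle $(\theta'-\theta)/2$.
\item If $v_i>v_j$, the two rays are disjoint, and so are the arcs.
\item If $v_i<v_j$, the rays cross transversally at one point of $\bbH$. The arcs then cross transversally once in each sheet that they share. They share one sheet if $|i-j|=1$, and none otherwise.
\end{itemize}
When $|i-j|=1$, we have $v_i<v_j$ if and only if $r_i$ is a local minimum of $g$, that is, $i$ is odd. This proves the claim.

\emph{Several variables.} Put $\Gamma_\alpha^\theta:=\prod_k(L^k\Gamma_{\alpha_k}^\theta)\subset\bbC^n$. This is a copy of $\bbR^n$ on which $G=c_\alpha+e^{\ii\theta}\sum_kL^{kd}s_k^2$. It meets the fibers over the ray $c_\alpha+e^{\ii\theta}(0,\infty)$ in a continuous family of spheres. Near the critical point these are the spheres of (PL1), so they represent the vanishing cycle.

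Let $c_\alpha<c_\beta$. The rays under $\Gamma_\alpha^\theta$ and $\Gamma_\beta^{\theta'}$ cross at one point $z\in\bbH$. The two spheres over $z$ intersect in $\Gamma_\alpha^\theta\cap\Gamma_\beta^{\theta'}$, which has $\prod_kE_{\alpha_k\beta_k}$ points. At such a point their tangent spaces meet only in $0$, so the spheres are transversal in the fiber. Hence $A(G,a)_{\alpha\beta}=(E^{\otimes n})_{\alpha\beta}$. Moreover $(E^{\otimes n})_{\beta\alpha}=0$, because $E_{ij}\ne0$ implies $v_i\le v_j$. Both sides of the asserted formula are symmetric with zero diagonal, so it follows.\qed

\subsection{Passing a crossing time}

Let $F_t$ be a continuous path of strictly Morse polynomials, with critical values $c_1(t),\dots,c_\mu(t)$ depending continuously on $t$. By (PL1), the matrix $A(F_t,a)$ is constant on every interval without crossing times. The next lemma describes an isolated crossing time. Any number of abscissas may coincide there, so we need no general position assumption.

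\begin{lem}\label{lem:cross}
Let $t^*$ be the only crossing time in $[t^-,t^+]$, with $t^-<t^*<t^+$. Order the indices $1,\dots,\mu$ by abscissa at $t^-$ and at $t^+$. Transform the first order into the second by swaps of adjacent indices, each swap involving two indices with the same abscissa at $t^*$. Start from $A=A(F_{t^-},a)$. For each swap in turn, of $i$ and $j$ with $\im c_i(t^*)<\im c_j(t^*)$, replace $A_{il}$ and $A_{li}$ by
\[
A_{il}+A_{ij}A_{jl}\qquad(l\ne i).
\]
The resulting matrix is $A(F_{t^+},a)$.
\end{lem}

\begin{proof}
We use $(u(z),\im z)$ as coordinates on $\bbC$, so that the segments defining $A$ are vertical. Choose disjoint closed squares $U_j$ of equal size, centered at the $c_j(t^*)$. Take them so small that squares whose centers have different abscissas have disjoint projections to the $u$-axis. The squares then form columns. After shrinking $[t^-,t^+]$, we may assume that $c_j(t)$ stays in the interior of $U_j$.

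Outside the interiors of the squares, parallel transport in $t$ identifies the local systems of all the $F_t$. Under this identification, the vanishing cycle defined by a path in $U_j$ from a point of $\partial U_j$ to $c_j(t)$ depends neither on $t$ nor on the path.

For a total order $\prec$ on the indices, define a class $\Delta_i^\prec$ as follows. Descend from the horizontal line along the column of $U_i$. Go around each square $U_j$ above $U_i$, on the left if $i\prec j$ and on the right otherwise. Then enter $U_i$ and end at its critical value. By the previous paragraph, the resulting vanishing cycle $\Delta_i^\prec$ does not depend on $t$.

If $t\ne t^*$ and $\prec$ is the order of the abscissas at $t$, then the vertical segment to $c_i(t)$ can be deformed into this path without meeting a critical value. So the classes $\Delta_i^\prec$ are the vanishing cycles that define $A(F_t,a)$.

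Now let $\prec'$ arise from $\prec$ by swapping adjacent indices $i,j$, where $U_j$ lies above $U_i$ in the same column. Only the path for $i$ changes, and it changes only in the side on which it passes $U_j$. Since $i$ and $j$ are adjacent, their paths pass every square above $U_j$ on the same side. So~\eqref{eq:jump} gives
\[
\Delta_i^{\prec'}=\Delta_i^\prec+\langle\Delta_i^\prec,\Delta_j^\prec\rangle\Delta_j^\prec,
\qquad
\Delta_l^{\prec'}=\Delta_l^\prec\quad(l\ne i).
\]
Taking intersection numbers gives the stated update.
\end{proof}

Two indices whose order differs at $t^-$ and $t^+$ have the same abscissa at $t^*$. Bubble sort swaps only such pairs, so it provides a suitable sequence of at most $\mu^2$ swaps.

\subsection{Proof of Theorem~\ref{thm:track}}

\emph{Step 1: the critical values of the pencil.} We compute $\chi_{G+\lambda(F-G)}$, with $\lambda$ an indeterminate, as in the critical point method \cite[Ch.~12]{BPR}. There are $d^{\Oh(n)}$ monomials of degree at most $(n+1)d$. Modulo the $k$th partial derivative, a monomial divisible by $X_k^{d-1}$ is a linear combination of monomials of lower degree. We can therefore compute the normal forms of all these monomials in order of increasing degree. Their coefficients are polynomials in $\lambda$ and the input, of degree and bit size $(nd)^{\Oh(1)}$. They give the $\mu\times\mu$ multiplication matrix, and then its characteristic polynomial and the discriminant of the latter. The cost is $d^{\Oh(n)}$.

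\emph{Step 2: the path.} The discriminant is a polynomial in $\lambda$ of some degree $M\le d^{\Oh(n)}$, and it vanishes neither at $0$ nor at $1$. The $M+1$ arcs
\[
\lambda_h(t):=t+\ii ht(1-t),\qquad 0\le t\le1,\quad h=0,\dots,M,
\]
meet only at their endpoints. So one of them avoids the zeros of the discriminant, and we find it by sampling in the variable $t$. Put $F_t:=G+\lambda_h(t)(F-G)$ and $\chi_t:=\chi_{F_t}$. The roots $c_j(t)$ of $\chi_t$ are simple, so they are real-analytic functions on $[0,1]$.

\emph{Step 3: the crossing times.} Let $a$ be a sufficiently large auxiliary number, as in the definition of $N$. It is admissible for both $G$ and $F$. For $i\ne j$, the analytic function $u(c_i(t))-u(c_j(t))$ is thus nonzero at $0$ and $1$, and it has finitely many zeros. Consequently
\[
\{(t,z,z')\in[0,1]\times\bbC^2\mid\chi_t(z)=\chi_t(z')=0,\ z\ne z',\ u(z)=u(z')\}
\]
is a finite subset of $\bbR^5$. It is defined by a bounded number of polynomials of degree $d^{\Oh(n)}$. Proposition~\ref{prop:sample}, applied in five variables, lists all its points with cost $d^{\Oh(n)}$. In particular there are $d^{\Oh(n)}$ crossing times. We sort them by pairwise comparisons.

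\emph{Step 4: the updates.} Between consecutive crossing times we label the critical values by the order of their abscissas. At $t=0$ this is the order of the integers $c_\alpha$, and the matrix is given by Proposition~\ref{prop:start}.

At a crossing time $t^*$, take auxiliary numbers $0<\varepsilon\ll\eta\ll1$ and put $t^\pm:=t^*\pm\varepsilon$. List the roots of $\chi_{t^-}$, $\chi_{t^*}$ and $\chi_{t^+}$ by sampling in $\bbR^2$. Each $c_j(t^\pm)$ is within $\eta$ of exactly one root of $\chi_{t^*}$, namely $c_j(t^*)$. This matches the three lists. Comparing abscissas and imaginary parts now gives the two orders and the other data needed in Lemma~\ref{lem:cross}. Each comparison involves only two roots, so the number of nested auxiliary numbers is bounded. Only a matrix over $\bbF_2$ is carried from one crossing time to the next. The total cost is therefore $d^{\Oh(n)}$, and at the end we have $A(F,a)$.

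\emph{Step 5: the weights.} We order the roots of $\chi_F$ by abscissa, determine which are real, and extract $N$. The ranks of the $N_k$ are found by Gaussian elimination over $\bbF_2$. Sampling the polynomial $\sum_k(\partial_kF)^2$ lists the real critical points. We sort them by their values and discard repetitions. The index of each is read from the characteristic polynomial of its Hessian by Descartes' rule of signs. This again has cost $d^{\Oh(n)}$.\qed

\section{From sublevel sets to semialgebraic sets}\label{sec:reduction}

We need a standard consequence of Hardt's triviality theorem \cite[\S9.3]{BCR}.

\begin{lem}\label{lem:monotone}
Let $(X_s)_{s>0}$ be a semialgebraic family of compact sets. In each of the following cases, the stated inclusion induces an isomorphism in homology for all large $s$.
\begin{enumerate}
\item The family decreases, and the inclusion is $\bigcap_rX_r\subseteq X_s$.
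\item The family increases, every compact subset of $\bigcup_rX_r$ lies in one of its members, and the inclusion is $X_s\subseteq\bigcup_rX_r$.
\end{enumerate}
\end{lem}

\begin{proof}
Hardt's theorem trivializes the family over some interval $(s_0,\infty)$, by homeomorphisms $\varphi_s:X_*\to X_s$. Let $s,s'>s_0$, with $X_s$ the smaller of the two sets. The maps $\varphi_{s'}\varphi_r^{-1}:X_s\to X_{s'}$, for $r$ between $s$ and $s'$, form a homotopy from a homeomorphism to the inclusion. So the inclusion is a homotopy equivalence. Case~1 follows from the continuity of \v{C}ech cohomology, since all the sets involved are compact polyhedra. Case~2 follows because singular chains have compact support.
\end{proof}

An inclusion that is an isomorphism in homology is a bijection on components, and it is an isomorphism in homology on each of them. We also note that a system of real equations can be replaced by the sum of their squares, which at most doubles the degree.

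\subsection{Proof of Proposition~\ref{prop:alg}}

After squaring, we may assume $V=\{P=0\}$ with $P\ge0$ of degree at most $2e$. Put $d:=2e+2$, and let $G$ be the start polynomial~\eqref{eq:G}.

(1) The polynomial $F:=G+\lambda P$ lies in $\mcF$. The discriminant of $\chi_F$ is a polynomial in $\lambda$ that is nonzero at $\lambda=0$. Hence $F$ is strictly Morse for all large $\lambda$. Take auxiliary numbers $1\ll\rho\ll\lambda$ and consider
\begin{equation}\label{eq:incl}
V\ \supseteq\ V\cap\{G\le\rho\}\ \subseteq\ K:=\{x\in\bbR^n\mid F(x)\le\rho\}.
\end{equation}
The middle set is compact and exhausts $V$ as $\rho$ grows. For fixed $\rho$, the compact set $K$ decreases to the middle set as $\lambda$ grows. By Lemma~\ref{lem:monotone}, both inclusions are isomorphisms in homology. By Theorem~\ref{thm:rank},
\[
\Po(V)=\sum_{F(\xi_k)\le\rho}\omega_k ,
\]
and Theorem~\ref{thm:track} computes this sum with cost $e^{\Oh(n)}$.

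(2) Let $x\ne y$ be points of $V$. In $\bbR^n\times\bbR$ consider the circle
\[
O:=\{(z,w)\mid(z-x)\wedge(y-x)=0,\ (z-x)\cdot(z-y)+w^2=0\}.
\]
It meets $\bbR^n\times\{0\}$ only in $(x,0)$ and $(y,0)$. The set $V':=(V\times\{0\})\cup O$ is the zero set of a polynomial of degree at most $2e+4$. It has as many components as $V$ if $x$ and $y$ are connected in $V$, and one fewer otherwise. So it suffices to apply~(1) to $V$ and $V'$.

(3) Let $x$ be the given point. We take $\rho>G(x)$ in~\eqref{eq:incl}. Then the component of $V$ through $x$ has the homology of the component of $K$ through $x$. By Theorem~\ref{thm:rank}, it remains to decide which critical points $\xi_k\in K$ are connected to $x$ in $K$.

Consider the algebraic set $\widetilde K:=\{(z,w)\mid F(z)+w^2=\rho\}$. Over a component of $K$, it is the union of the two graphs $w=\pm\sqrt{\rho-F}$. These graphs meet, since the component is compact and $F=\rho$ at its boundary points. So the components of $\widetilde K$ correspond to those of $K$. We lift $x$ and $\xi_k$ to $\widetilde K$, with the two square roots as auxiliary numbers, and apply~(2).\qed

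\subsection{Proof of Propositions~\ref{prop:pieces} and~\ref{prop:basic}}

\begin{proof}[Proof of Proposition~\ref{prop:pieces}]
For a sign vector $\sigma$, put $\pi_\sigma:=\prod_{\sigma_i\ne0}p_i$ and
\[
V_\sigma:=\{(x,w)\in\bbR^{n+1}\mid w\,\pi_\sigma(x)=1,\ p_i(x)=0\text{ whenever }\sigma_i=0\}.
\]
This set is defined by a polynomial of degree $\Oh(qD)$, so Proposition~\ref{prop:alg} applies to it with cost $(qD)^{\Oh(n)}$. The signs of all the $p_i$ are locally constant on $V_\sigma$. Hence $x\mapsto(x,1/\pi_\sigma(x))$ maps each piece in $S_\sigma$ homeomorphically onto a component of $V_\sigma$. When we lift a point, we treat $1/\pi_\sigma(x)$ as an auxiliary number.

(1) Two points lie in the same piece if and only if they have the same sign vector $\sigma$ and their lifts are connected in $V_\sigma$. Proposition~\ref{prop:alg}(2) decides this. Sampling gives $(qD)^{\Oh(n)}$ points that meet all pieces, and pairwise tests leave one point in each. The same test locates any given point.

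(2) The Poincar\'e polynomials are given by Proposition~\ref{prop:alg}(3). For the dimensions, take a large auxiliary number $\rho$ and consider the compact algebraic set
\[
Z_\sigma:=\{(x,w,w')\mid(x,w)\in V_\sigma,\ \|x\|^2+w^2+w'^2=\rho\}.
\]
Its projection to $\bbR^n$ has finite fibers and maps each component into a single piece. For large $\rho$, the image contains a subset of full dimension of every piece $C\subseteq S_\sigma$. So $\dim C$ is the largest dimension of a component of $Z_\sigma$ lying over $C$.

We claim that a component $Z$ of a compact real algebraic set satisfies $\dim Z=\deg\Po(Z)$. This classical fact is also used, for the whole set, in \cite[Lemma~2.4]{LS}. Let $k=\dim Z$; the case $k=0$ is clear. By Sullivan's theorem (\cite{Sul}, \cite[\S11.2]{BCR}), the link of every point of a real algebraic set has even Euler characteristic. Triangulate $Z$. At an interior point of a $(k-1)$-simplex, the Euler characteristic of the link has the parity of the number of adjacent $k$-simplices. So the sum of all $k$-simplices is a nonzero cycle modulo~2. As there are no simplices of higher dimension, the claim follows.

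It now suffices to sample $Z_\sigma$, apply Proposition~\ref{prop:alg}(3) to each sample point, and locate its projection by~(1).

(3) We use two nested small parameters, in the spirit of~\cite{GV}. Take auxiliary numbers $0<\varepsilon\ll\delta\ll1$. For each $\sigma$ with $S_\sigma\ne\varnothing$, the set
\[
K_\sigma:=\{x\in S_\sigma\mid\delta\|x\|^2\le1,\ \pi_\sigma(x)^2\ge\delta\}
\]
is compact. We claim that a piece $C\subseteq S_\sigma$ touches a piece $C'$ if and only if $C\times C'$ meets
\[
R_\sigma:=\{(x,y)\in K_\sigma\times\bbR^n\mid\|x-y\|^2\le\varepsilon\}.
\]
If $x\in C\cap\overline{C'}$, then $x\in K_\sigma$ for small $\delta$, and a suitable $y\in C'$ exists for every $\varepsilon$. Conversely, suppose $C\cap\overline{C'}=\varnothing$. Then the compact set $C\cap K_\sigma$ is empty or has positive distance from $C'$, so $C\times C'$ misses $R_\sigma$ for small $\varepsilon$. There are finitely many pairs of pieces, so the claim holds for all of them at once.

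Apply Proposition~\ref{prop:sample} in $2n$ variables to the $2q+3$ polynomials
\[
p_i(x),\quad p_i(y),\quad 1-\delta\|x\|^2,\quad\pi_\sigma(x)^2-\delta,\quad\varepsilon-\|x-y\|^2,
\]
whose degrees are at most $2qD$. If a connected component of a sign condition on them meets $R_\sigma\cap(C\times C')$, it is contained in that set. So this set is nonempty if and only if it contains a sample point. For each sample point $(x,y)\in R_\sigma$ we locate $x$ and $y$ by~(1). This lists exactly the touching pairs, with total cost $(qD)^{\Oh(n)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:basic}]
Let $K_\varepsilon:=\{f_1+\varepsilon\ge0,\dots,f_r+\varepsilon\ge0\}$, which is compact. As $\delta$ decreases to $0$, the sets $K_0$ exhaust $W$. By Lemma~\ref{lem:monotone}, $K_0$ has the homology of $W$ for small $\delta$. Fix such a $\delta$. By the same lemma, $K_0\subseteq K_\varepsilon$ is an isomorphism in homology for all small $\varepsilon$. The open set in the statement is the union of the $K_{\varepsilon'}$ with $0<\varepsilon'<\varepsilon$, and each of its compact subsets lies in one of them. So it has the homology of $K_0$ as well.
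\end{proof}

\subsection{Proof of Theorem~\ref{thm:path}}

\emph{A ball containing a path.} The points $x$ and $y$ are connected in $W\cap\{\|z\|\le R\}$ for all large $R$. Run the test of Theorem~\ref{thm:main}(ii) on this set, with $R$ as a large auxiliary number. The polynomials in $R$ whose signs are tested have bit size $\tau(qD)^{\Oh(n)}$. By Cauchy's root bound, the test gives the same answer for $R=2^\ell$, for some $\ell\le\tau(qD)^{\Oh(n)}$. We find the least $\ell\ge0$ with a positive answer by trial.

\emph{Balls and links.} Put $\varrho_j:=2^{\ell-j}$. A \emph{ball of level $j$} is a closed ball of radius $\varrho_j$ with center in the lattice $(2\varrho_j/\lceil\sqrt n\rceil)\bbZ^n$. The balls of each level cover $\bbR^n$. A ball of level $j$ meets $2^{\Oh(n)}$ balls of level $j+1$, which we call its \emph{children}. Indeed, they correspond to integer vectors of Euclidean norm at most $3\sqrt n$. Such vectors have $1$-norm at most $3n$, so they can also be listed in time $2^{\Oh(n)}$.

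A \emph{link of level $j$} is a triple $(x',y',B)$, where $B$ is a ball of level $j$ and $x',y'$ lie in the same component of $W\cap B$. We have found a link of level $0$ from $x$ to $y$.

\emph{Subdividing a link.} Let $(x',y',B)$ be a link. For every pair $B',B''$ of children of $B$, compute sample points of $W\cap B'\cap B''$. Form the graph whose vertices are these points together with $x'$ and $y'$. Join two vertices if they are connected in $W\cap B'$ for some child $B'$. Theorem~\ref{thm:main}(ii) and Lemma~\ref{lem:aux} compute this graph.

We claim that the graph connects $x'$ to $y'$. The components of the sets $W\cap B'$ are finite in number, and they are closed because $W$ is. They cover the component of $W\cap B$ that contains $x'$ and $y'$. So there is a chain of them from $x'$ to $y'$ in which consecutive members intersect. Each such intersection is a union of components of some $W\cap B'\cap B''$, and hence it contains a sample point. This proves the claim.

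Fix a bound $J\le(qD)^{\Oh(n)}$, with $J\ge2$, on the number of vertices of these graphs. Choose a shortest path from $x'$ to $y'$ by a fixed rule, and repeat its last vertex if necessary. This replaces the link by exactly $J$ consecutive links of level $j+1$, whose balls are children of $B$.

\emph{The path.} After $j$ rounds of subdivision we have $J^j$ consecutive links from $x$ to $y$. Define $\gamma(i/J^j)$, for $0\le i\le J^j$, to be their endpoints in order. These definitions agree for different $j$. The center of a child of a ball of level $i$ lies within $3\varrho_i/2$ of the center of that ball. So all endpoints descending from a link of level $j$ lie within $4\varrho_j$ of the center of its ball. Hence $\gamma$ is uniformly continuous, and it extends to a continuous map on $[0,1]$. Its values lie in $W$, because $W$ is closed. On each interval $[i/J^j,(i+1)/J^j]$ it varies by at most $8\varrho_j$.

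To approximate $\gamma(t)$, subdivide at each level only one link, whose interval contains $t$. At level $j=\ell+k+3$ we have $8\varrho_j=2^{-k}$, and we return an endpoint of that link. Each level takes $(qD)^{\Oh(n)}$ sampling and connectivity computations, on at most $q+2$ polynomials of bit size $\Oh(\tau+\ell+k+\log n)$. Every sample point is determined by $p$ and two balls, so algebraic degrees do not accumulate from one level to the next. The stated bound follows.\qed

\section{Concluding remarks}\label{sec:concl}

\noindent{\bf (1)} The path in Theorem~\ref{thm:path} is given by an evaluation procedure, and it need not be semialgebraic. Our results therefore do not improve the known bounds on the size of roadmaps. For arbitrary real algebraic sets, connecting paths of total degree $(n^{\log n}D)^{\Oh(n\log n)}$ are constructed in~\cite{BR14}.

\begin{question}
Can any two points in a component of a real algebraic set defined in degree $D$ be joined, inside that set, by a semialgebraic path of total degree $D^{\Oh(n)}$?
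\end{question}

\noindent{\bf (2)} The coefficients $\bbF_2$ enter because complex conjugation has order two. This loses nothing for components and dimension, but it gives no access to odd torsion.

\begin{question}
Can the integral homology of $W(p,\Phi)$ be computed with an exponent linear in $n$, that is, with $\size(\Phi)(qD)^{\Oh(n)}$ operations?
\end{question}

\noindent{\bf (3)} Unlike the algorithm of~\cite{BCTC2}, ours relies on exact sign tests, and the nested auxiliary numbers make the constant in its exponent large. Its core, however, only needs the braid traced by $(d-1)^n$ critical values along one homotopy. Such braids can be computed from certified numerical approximations~\cite{GL}. This suggests studying a numerical version of \textsc{Weights} for well-conditioned inputs.

{\small
\begin{thebibliography}{99}

\bibitem{AC75} N.~A'Campo. Le groupe de monodromie du d\'eploiement des singularit\'es isol\'ees de courbes planes~I. \emph{Math. Ann.} 213, 1975.

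\bibitem{AC03} N.~A'Campo. Monodromy of real isolated singularities. \emph{Topology} 42, 2003.

\bibitem{AGV} V.~I. Arnold, S.~M. Gusein-Zade and A.~N. Varchenko. \emph{Singularities of Differentiable Maps, Vol.~II}. Birkh\"auser, 1988.

\bibitem{BPR00} S.~Basu, R.~Pollack and M.-F. Roy. Computing roadmaps of semi-algebraic sets on a variety. \emph{J. Amer. Math. Soc.} 13, 2000.

\bibitem{BPR} S.~Basu, R.~Pollack and M.-F. Roy. \emph{Algorithms in Real Algebraic Geometry}, 2nd ed. Springer, 2006.

\bibitem{BR14} S.~Basu and M.-F. Roy. Divide and conquer roadmap for algebraic sets. \emph{Discrete Comput. Geom.} 52, 2014.

\bibitem{BRSS} S.~Basu, M.-F. Roy, M.~Safey El Din and \'E.~Schost. A baby step--giant step roadmap algorithm for general algebraic sets. \emph{Found. Comput. Math.} 14, 2014.

\bibitem{Ber} S.~J. Berkowitz. On computing the determinant in small parallel time using a small number of processors. \emph{Inform. Process. Lett.} 18, 1984.

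\bibitem{BCR} J.~Bochnak, M.~Coste and M.-F. Roy. \emph{Real Algebraic Geometry}. Springer, 1998.

\bibitem{Bredon} G.~E. Bredon. \emph{Introduction to Compact Transformation Groups}. Academic Press, 1972.

\bibitem{BCL} P.~B\"urgisser, F.~Cucker and P.~Lairez. Computing the homology of basic semialgebraic sets in weak exponential time. \emph{J. ACM} 66(1), 2018.

\bibitem{BCTC1} P.~B\"urgisser, F.~Cucker and J.~Tonelli-Cueto. Computing the homology of semialgebraic sets. I: Lax formulas. arXiv:1807.06435.

\bibitem{BCTC2} P.~B\"urgisser, F.~Cucker and J.~Tonelli-Cueto. Computing the homology of semialgebraic sets. II: General formulas. arXiv:1903.10710.

\bibitem{Canny} J.~Canny. \emph{The Complexity of Robot Motion Planning}. MIT Press, 1988.

\bibitem{DK} A.~Degtyarev and V.~Kharlamov. Topological properties of real algebraic varieties: du c\^ot\'e de chez Rokhlin. \emph{Russian Math. Surveys} 55, 2000.

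\bibitem{DE} C.~J.~A. Delfinado and H.~Edelsbrunner. An incremental algorithm for Betti numbers of simplicial complexes on the 3-sphere. \emph{Comput. Aided Geom. Design} 12, 1995.

\bibitem{Gab} A.~Gabrielov. Intersection matrices for certain singularities. \emph{Funct. Anal. Appl.} 7, 1973.

\bibitem{GV} A.~Gabrielov and N.~Vorobjov. Approximation of definable sets by compact families, and upper bounds on homotopy and homology. \emph{J. London Math. Soc.} 80, 2009.

\bibitem{GL} A.~Guillemot and P.~Lairez. Computing braids from approximate data. arXiv:2601.23073.

\bibitem{GZ} S.~M. Gusein-Zade. Intersection matrices for certain singularities of functions of two variables. \emph{Funct. Anal. Appl.} 8, 1974.

\bibitem{Koi} P.~Koiran. The real dimension problem is $\mathrm{NP}_{\bbR}$-complete. \emph{J. Complexity} 15, 1999.

\bibitem{LPV} P.~Lairez, E.~Pichon-Pharabod and P.~Vanhove. Effective homology and periods of complex projective hypersurfaces. \emph{Math. Comp.} 93, 2024.

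\bibitem{LS} P.~Lairez and M.~Safey El Din. Computing the dimension of real algebraic sets. \emph{Proc. ISSAC}, 2021.

\bibitem{Lam} K.~Lamotke. The topology of complex projective varieties after S.~Lefschetz. \emph{Topology} 20, 1981.

\bibitem{Milnor} J.~Milnor. \emph{Morse Theory}. Princeton University Press, 1963.

\bibitem{PSS} R.~Pr\'ebet, M.~Safey El Din and \'E.~Schost. Computing roadmaps in unbounded smooth real algebraic sets II: algorithm and complexity. arXiv:2402.03111.

\bibitem{Ren} J.~Renegar. On the computational complexity and geometry of the first-order theory of the reals, I--III. \emph{J. Symbolic Comput.} 13, 1992.

\bibitem{SS11} M.~Safey El Din and \'E.~Schost. A baby steps/giant steps probabilistic algorithm for computing roadmaps in smooth bounded real hypersurface. \emph{Discrete Comput. Geom.} 45, 2011.

\bibitem{SS17} M.~Safey El Din and \'E.~Schost. A nearly optimal algorithm for deciding connectivity queries in smooth and bounded real algebraic sets. \emph{J. ACM} 63(6), 2017.

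\bibitem{ST} M.~Safey El Din and E.~Tsigaridas. A probabilistic algorithm to compute the real dimension of a semi-algebraic set. arXiv:1304.1928.

\bibitem{SchSh} J.~T. Schwartz and M.~Sharir. On the ``piano movers'' problem~II. \emph{Adv. in Appl. Math.} 4, 1983.

\bibitem{Sul} D.~Sullivan. Combinatorial invariants of analytic spaces. \emph{Lecture Notes in Math.} 192, Springer, 1971.

\bibitem{Vas} V.~A. Vassiliev. \emph{Applied Picard--Lefschetz Theory}. American Mathematical Society, 2002.

\bibitem{Vor} N.~Vorobjov. Complexity of computing the local dimension of a semialgebraic set. \emph{J. Symbolic Comput.} 27, 1999.

\end{thebibliography}
}
\end{document}
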